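\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Co}{\mathcal{C}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\x}{\mathfrak{x}}
\newcommand{\SU}{\on{SU}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\res}{\on{res}}
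\newcommand{\rk}{\on{rk}}
\newcommand{\qu}{/\kern-.7ex/}

\begin{document}

\title[Base points in the quantization of moduli spaces]
{Base points in the quantization of moduli spaces of flat bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We will show that the level $k$ quantization of the moduli space of flat
$\SU(n)$-bundles over a closed Riemann surface has no base points if
$k\ge n/2$. This proves a conjecture of Popa; the earlier bounds were
quadratic in $n$. The result extends to surfaces with boundary and to all
compact, simple, simply connected groups. As an application, we obtain a
saturation theorem for Verlinde numbers with a factor depending only on the
group. We also construct base points, in every genus $\ge 2$, whenever
$n\ge 6(k+1)^2$.
\end{abstract}

\maketitle

\section{Introduction}
The moduli space $M$ of flat $G$-bundles over a surface, with boundary
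holonomies in given conjugacy classes, is a symplectic quotient of a
q-Hamiltonian space \cite{AMM}. Its level $k$ quantization is an integer, given
by the Verlinde formula \cite{AMW}. Meinrenken obtained this integer from
twisted $K$-homology, first for $G=\SU(2)$ \cite{M1} and then in general
\cite{M2}. Once the surface is given a complex structure, the same integer is
the dimension of the space of holomorphic sections of a line bundle, and one may
ask how much of $M$ these sections see. A point at which they all vanish is
called a \emph{base point}. It is a classical state to which no coherent state
is attached. Base points disappear at sufficiently high multiples of the level,
but the index formula does not tell us how high one has to go.

For closed surfaces and $G=\SU(n)$, this question goes back to Raynaud
\cite{Ray}. He showed that level $1$ has no base points for $n=2$, but that it
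can have base points in higher rank, for instance for $n=4$ in genus $2$.
Faltings \cite{F1} proved that every semistable bundle is detected by a theta
function of some level, and Le Potier \cite{LP} and Hein \cite{He} made this
effective. Popa \cite{Po} and Popa-Roth \cite{PR} reached the bound
$k\ge \lfloor n^2/4\rfloor$, which to our knowledge is the best one available.
Gavioli \cite{Ga} extended the method to parabolic bundles. It rests on
dimension estimates for Quot schemes, and the quadratic term is the dimension of
a Grassmannian. Popa \cite[Section 5]{Po} conjectured that the linear bound
$k\ge n-1$ should suffice.

In this paper we prove Popa's conjecture, with half of the conjectured bound. For
flat $\SU(n)$-bundles over any closed Riemann surface of genus $\ge 2$, we will
show that
\[
\begin{array}{lcl}
k\ge n/2 &\Longrightarrow& \mbox{there are no base points at level $k$},\\[2pt]
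n\ge 6(k+1)^2 &\Longrightarrow& \mbox{there are base points at level $k$}
\end{array}
\]
(Corollary \ref{cor:popa} and Theorem \ref{th:lower}). The first statement is a
special case of Theorem \ref{th:main}, which allows any genus, any number of
boundary components, and any compact, simple, simply connected group. For
$\SU(n)$ it says that if $k$ is an admissible level for the boundary
holonomies, then level $mk$ has no base points for all $m\ge n/2$. In particular,
the $\SU(2)$-moduli spaces of \cite{M1} have no base points at any admissible
level. For general $G$ it gives an explicit integer $\kappa$, depending only on
$G$, such that $M$ is non-empty if and only if its Verlinde number at level
$\kappa k$ is non-zero.

The proof does not estimate the dimension of any Quot scheme. We test a
semistable bundle $E$ against a generic deformation $W$ of an $m$-fold direct
sum. The family of these deformations has a $\GL(m)$-symmetry, which forces the
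rank of every bundle of weight $\pm1$ over its base to be divisible by $m$. We
apply this to a space of meromorphic maps $W\to E$ whose values span fewer than
$m$ dimensions, and conclude that these values are zero. A destabilizing
subbundle of $E$ results.

Several ingredients come from elsewhere. The use of first order deformations is
due to Faltings \cite{F1}, and has a counterpart for quivers in the work of
Schofield \cite{Sch} and Crawley-Boevey \cite{CB}. The divisibility is the
familiar obstruction to Poincar\'e bundles \cite{Ram,DN}. Our use of it was
suggested by the regularity lemma of Ivanyos-Qiao-Subrahmanyam \cite{IQS}, from
which Derksen-Makam \cite{DM} obtained a linear bound for semi-invariants of
matrices. Their bound involves the size of the matrices, which in our setting
grows with the genus and the number of boundary components. Our treatment of the
limiting case $n=2m$ resembles an argument of \AA dlandsvik \cite{Ad} for secant
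varieties, and our base points, like the lower bound in \cite{DM}, come from the
Cayley-Hamilton theorem. We do not determine the exact growth of the threshold
between $\sqrt n$ and $n$, and we do not improve the bounds of \cite{EP} for
separating points.

\medskip
\noindent{\bf Notation.}
Throughout, $G$ is a compact, simple, simply connected Lie group with maximal
torus $T$, and $B\subset G_\C$ is the Borel subgroup containing the positive
root subgroups. We identify $\mathfrak t^*$ with $\mathfrak t$ by the basic inner
product, for which long roots satisfy $\alpha\cdot\alpha=2$. The real weight
lattice is denoted $\Lambda^*$. The alcove $\mathfrak A$ is defined by
$0\le \alpha\cdot\xi\le 1$ for all positive roots $\alpha$. Let
$\ell\in\{1,2,3\}$ be the ratio of the squared lengths of long and short roots.
Then
\begin{equation}\label{eq:ell}
\ell\,\alpha\cdot\mu\in\Z\quad\mbox{ for $\alpha$ in the root lattice and }
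\mu\in\Lambda^*.
\end{equation}
The weights $\mu$ of a representation $V$, listed with multiplicity, satisfy
\begin{equation}\label{eq:dynkin}
\sum_\mu\mu=0,\qquad \sum_\mu(\mu\cdot\xi)\,\mu=d_V\,\xi,
\end{equation}
where $d_V$ is the Dynkin index. We fix a compact connected Riemann surface $X$
of genus $h$, with distinct points $x_1,\ldots,x_r$, where $r\ge 0$. Fibers of
bundles and values of bundle maps are indicated by subscripts. A statement holds
for \emph{generic} points of a variety if it holds on a dense Zariski open
subset.

\section{The quantization of moduli spaces}
This Section recalls the two descriptions of the quantization, and gives the
precise definition of base points.

\subsection{Verlinde numbers}
Let $k\ge1$, and let $\lambda=(\lambda_1,\ldots,\lambda_r)$ with
$\lambda_i\in\Lambda^*\cap k\mathfrak A$. Put $\xi_i=\lambda_i/k$, and let
$\Co_i$ be the conjugacy class of $\exp\xi_i$. The flat $G$-bundles over
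$X\backslash\{x_1,\ldots,x_r\}$ with boundary holonomies in the $\Co_i$ are
classified by
\[ M=(D(G)^h\times\Co_1\times\cdots\times\Co_r)\qu G, \]
where $D(G)$ is the double \cite{AMM}. We write $\Q_k(\lambda)$ for the level $k$
quantization of $M$. Since quantization commutes with reduction \cite{AMW,M2},
it is the coefficient of $\tau_0$ in the element
\[ \Big(\sum_\mu\tau_\mu\tau_{\mu^*}\Big)^h\,\tau_{\lambda_1}\cdots\tau_{\lambda_r} \]
of the level $k$ fusion ring, and this coefficient is zero if $M$ is empty. It
is also zero unless
\begin{equation}\label{eq:adm}
\lambda_1+\cdots+\lambda_r\ \mbox{ lies in the root lattice.}
\end{equation}
We call the level \emph{admissible} if \eqref{eq:adm} holds, and assume this from
now on. Replacing $(k,\lambda)$ by a positive integer multiple does not change
$M$.

\subsection{Parabolic bundles}
Let $\B$ be the stack of holomorphic $G_\C$-bundles $P\to X$ with a reduction to
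$B$ at each $x_i$. For $\mu\in\Lambda^*$, the $i$-th reduction and the character
$\mu$ of $B$ define a line bundle $L_i(\mu)\to\B$. Let $L\to \B$ be the pull-back
of the positive generator of the Picard group of the stack of $G_\C$-bundles,
and put
\[ L(k,\lambda)=L^k\otimes L_1(-\lambda_1)\otimes\cdots\otimes L_r(-\lambda_r).\]
We will use two known facts \cite{F2,KNR,LS}. First,
\begin{equation}\label{eq:verlinde}
\dim H^0(\B,L(k,\lambda))=\Q_k(\lambda).
\end{equation}
Second, for any representation $V$ with associated bundle $V_P$, the line bundle
over $\B$ with fibers $\det H^1(X,V_P)\otimes\det H^0(X,V_P)^{-1}$ is isomorphic
to $L^{d_V}$.

\subsection{Base points}\label{subsec:base}
Consider a flat $G$-bundle representing a point of $M$, and let $z$ be a local
coordinate at $x_i$. Near $x_i$ there is a multi-valued flat frame $e$ that
changes to $e\exp(-\xi_i)$ along a counterclockwise loop. Let
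$z^{\xi_i}\in T_\C$ be the element acting on the $\mu$-weight space of any
representation as $z^{\mu\cdot\xi_i}$. Then $e\,z^{\xi_i}$ is a single-valued
holomorphic frame of the complexified bundle. We use it to extend the bundle
across $x_i$, and to define a reduction to $B$ there. The points of $\B$ obtained
in this way will be called \emph{flat}.

\begin{definition}
A \emph{base point} of $L(k,\lambda)$ is a flat point of $\B$ at which all
sections of $L(k,\lambda)$ vanish.
\end{definition}

For $G=\SU(n)$, the theorems of Narasimhan-Seshadri and Mehta-Seshadri \cite{MS}
identify $M$ with a projective moduli space of semistable bundles, and this is
the usual notion of base point.

\section{Vector bundles over orbifold curves}
We will encode the boundary conditions by cone points. For closed surfaces, the
reader may take $\X=X$ in this Section and the next two.

\subsection{Basic definitions}
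Given $N\ge 1$, let $\pi\colon\X\to X$ be the orbifold with a cone point $\x_i$ of
order $N$ over each $x_i$. A chart at $\x_i$ is a disk with coordinate $\zeta$,
where $\zeta^N=z$. The other points of $\X$ are called \emph{ordinary}. Every
vector bundle over $\X$ is an iterated extension of line bundles, and every line
bundle has the form
\begin{equation}\label{eq:line}
\pi^*J\,\big({\textstyle\sum_i}\, j_i\x_i\big),\qquad 0\le j_i<N,
\end{equation}
for a line bundle $J\to X$. Its degree is $\deg J+\sum_i j_i/N$. The functor
$\pi_*$ is exact, with $\pi_*\O(a\x_i)=\O(\lfloor a/N\rfloor x_i)$, and it takes
the canonical bundle $\omega$ of $\X$ to that of $X$. Thus cohomology may be
computed on $X$, and the usual theorems on semicontinuity and base change apply.
For vector bundles $W,E$, the Euler form
\[ \chi(W,E)=\dim\Hom(W,E)-\dim\Ext^1(W,E) \]
is additive and is constant in families. Serre duality reads
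$\Ext^1(W,E)^*=\Hom(E,W\otimes\omega)$.

At each ordinary point $p$ we fix a local parameter. It trivializes $\omega_p$,
and it gives any $u\in\Hom(W,E(p))$ a residue $\res_pu\in\Hom(W_p,E_p)$. For
$\psi\in\Hom(E,W\otimes\omega)$, the trace of $\psi u$ is a meromorphic $1$-form
on $X$ with no pole outside $p$. Therefore
\begin{equation}\label{eq:residue}
\on{tr}(\psi_p\circ\res_pu)=0.
\end{equation}

\subsection{Versal families}
Suppose $\GL(m)=\GL(m,\C)$ acts on a variety, with the scalar matrices acting
trivially. An equivariant vector bundle has \emph{weight} $w$ if the scalar $t$
acts on its fibers as $t^w$.

\begin{definition}\label{def:versal}
An \emph{$m$-versal family} is a smooth connected $\GL(m)$-variety $S$, together
with an equivariant vector bundle $\W\to\X\times S$ with members $W_s\to\X$, such
that:
\begin{itemize}
\item[(i)] The scalars act trivially on $S$, and $\W$ has weight $1$ or $-1$.
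\item[(ii)] The action on $S$ has a fixed point.
\item[(iii)] Given a family of vector bundles over $\X$, parametrized by a scheme
$S'$ of finite type, any isomorphism between a member of this family and some
$W_s$ extends, over a neighborhood in $S'$, to an isomorphism with a pull-back
of $\W$.
\end{itemize}
\end{definition}

The dual of an $m$-versal family is again $m$-versal.

\begin{lemma}\label{lem:versal}
For any vector bundle $W_0\to\X$ and any $m\ge1$, there is an $m$-versal family
containing $W_0\otimes\C^m$.
\end{lemma}
\begin{proof}
Let $D$ be a divisor of large degree on $X$, and put $A=W_0(-\pi^*D)^{\oplus2}$.
Two sections generating $\O(D)$ give a surjection $A\to W_0$, and
$\Ext^1(A,W_0)=0$. By Olsson-Starr \cite{OS}, the quotients of $A\otimes\C^m$ are
parametrized by a scheme whose connected components are projective. Consider its
open subset of locally free quotients $W$ with $\Ext^1(A,W)=0$, and let $S$ be the
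connected component containing $W_0\otimes\C^m$. If $K$ is the kernel of such a
quotient, then $\Ext^1(K,W)$ is a quotient of $\Ext^1(A\otimes\C^m,W)=0$. Hence
$S$ is smooth. The group $\GL(m)$ acts on $S$ and fixes the point
$W_0\otimes\C^m$, and the universal quotient $\W$ has weight $1$. For (iii), the
vanishing of $\Ext^1(A,W_s)$ allows us to extend the surjection
$A\otimes\C^m\to W_s$ over a neighborhood in $S'$. This defines the required map
to $S$.
\end{proof}

\subsection{Deformation of homomorphisms}\label{subsec:def}
Fix an $m$-versal family and a vector bundle $E\to\X$. Let $\nu$ be the minimum
of $\dim\Hom(W_s,E)$, and let $U\subset S$ be the invariant open subset where it
is attained. The spaces
\[ H_s=\Hom(W_s,E),\qquad H_s'=\Hom(E,W_s\otimes\omega) \]
are the fibers of equivariant vector bundles $\H,\H'$ over $U$, of weights
$\pm1$. Their formation commutes with base change. For an ordinary point $p$, we
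write $\W_p\to S$ for the restriction of $\W$. When $s$ is understood we write $W$
for $W_s$.

\begin{lemma}\label{lem:deform}
Let $s\in U$ and $\phi\in H_s$. Let $p$ be an ordinary point and $Y\in\End(W_p)$.
Then there exists $\dot\phi\in\Hom(W,E(p))$, with
\[ \res_p\dot\phi=\phi_p\circ Y, \]
having the following property. If $q\neq p$ is an ordinary point such that the
rank of $\phi_q$ is maximal among all elements of the total space of $\H$, then
\[ \dot\phi_q(\ker\phi_q)\subset\on{im}\phi_q. \]
\end{lemma}
\begin{proof}
Let $z$ be the local parameter at $p$, trivialize $W$ near $p$, and let
$\C[\epsilon]$ be the ring of dual numbers. Define a first order deformation
$W_\epsilon$ of $W$, equal to $W\otimes\C[\epsilon]$ away from $p$, whose sections
near $p$ are the images of regular sections under $1-\epsilon Y/z$. By Definition
\ref{def:versal}(iii), it is pulled back from $\W$ by a tangent vector to $U$ at
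$s$. Lift this to a tangent vector to the total space of $\H$ at $\phi$. We obtain
a homomorphism $W_\epsilon\to E\otimes\C[\epsilon]$, which away from $p$ has the
form $\phi+\epsilon\dot\phi$. Its regularity at $p$ means that
$\dot\phi-\phi Y/z$ is regular. This gives the formula for the residue.

Let $\rho$ be the rank of $\phi_q$. If it is maximal, then the minors of size
$\rho+1$ of the tautological map $\W_q\to E_q$ vanish identically on the total
space of $\H$, which is a smooth variety. Hence they vanish for
$\phi_q+\epsilon\dot\phi_q$. This says that $\dot\phi_q$ maps $\ker\phi_q$ into
$\on{im}\phi_q$.
\end{proof}

Applying \eqref{eq:residue} to $\dot\phi$, we find
$\on{tr}(\psi_p\phi_pY)=0$ for all $Y$. Thus
\begin{equation}\label{eq:petri}
\psi\circ\phi=0\qquad\mbox{ for all }s\in U,\ \phi\in H_s,\ \psi\in H'_s.
\end{equation}

\section{Divisibility}
In this Section, $S$ is the base of an $m$-versal family and $U\subset S$ is any
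non-empty invariant open subset. Since $S$ is irreducible, $U$ is dense.

\begin{lemma}\label{lem:weight}
If an equivariant vector bundle over $U$ has rank $\rho$ and weight $w$, then $m$
divides $w\rho$.
\end{lemma}
\begin{proof}
Passing to the determinant, we may assume $\rho=1$. Since $S$ is smooth, the
underlying line bundle extends to $S$. The action is an isomorphism between the
two pull-backs of this extension to $\GL(m)\times S$, defined over
$\GL(m)\times U$. As a rational section of a line bundle, it has a divisor of the
form $\GL(m)\times D$. Over the group unit it is the identity, so $D=0$. Hence the
action extends to all of $S$, and by density it still has weight $w$. On the
fiber over a fixed point, $\GL(m)$ acts by a power of the determinant. Therefore
$m$ divides $w$.
\end{proof}

In particular, an equivariant bundle of weight $\pm1$ and of rank less than $m$
is zero. We will also need the following consequence.

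\begin{lemma}\label{lem:span}
Let $\mathcal A,\mathcal A'$ be equivariant vector bundles over $U$, where
$\mathcal A$ has weight $\pm1$. Let $F$ be a finite-dimensional vector space with
the trivial action, and let $\beta\colon\mathcal A\otimes\mathcal A'\to U\times F$
be an equivariant bundle map. Suppose that its images $F_s\subset F$ have
dimension at most $m$. Then, for generic $s\in U$ and generic
$a\in\mathcal A_s$,
\[ \beta(a,\mathcal A'_s)=F_s. \]
\end{lemma}
\begin{proof}
Let $\rho\le m$ be the maximal dimension of the subspaces
$\beta(a,\mathcal A'_s)$. After shrinking $U$, it is attained for every $s$ and
generic $a\in\mathcal A_s$. If $\rho=0$ or $\rho=m$ there is nothing to prove, so
assume $0<\rho<m$.

Consider polynomial maps $\iota\colon\mathcal A_s\to\wedge^\rho F$ satisfying
\begin{equation}\label{eq:plucker}
\iota(a)\wedge\beta(a,b)=0\qquad\mbox{ for all }a\in\mathcal A_s,\ b\in\mathcal A'_s.
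\end{equation}
For generic $a$, this means that $\iota(a)$ lies in the line
$\wedge^\rho\beta(a,\mathcal A'_s)$. Hence any two solutions are proportional over
the field of rational functions on $\mathcal A_s$. For suitable
$b_1,\ldots,b_\rho$, the map
\[ a\mapsto\beta(a,b_1)\wedge\cdots\wedge\beta(a,b_\rho) \]
is a non-zero solution, homogeneous of degree $\rho$. Dividing by the greatest
common divisor of its components gives a homogeneous solution $\iota_s$, of degree
$d(s)\le\rho$. By unique factorization, every solution is a polynomial multiple
of $\iota_s$.

The homogeneous solutions of \eqref{eq:plucker} of degree $d$ form the kernel of
an equivariant bundle map defined on $S^d\mathcal A^*\otimes\wedge^\rho F$.
Shrinking $U$ again, we may assume that these kernels have constant rank for all
$d\le\rho$. Then $d(s)=d$ is constant, and the lines $\C\iota_s$ form an
equivariant line bundle of weight $\mp d$. By Lemma \ref{lem:weight}, $m$ divides
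$d$. Since $d\le\rho<m$, it follows that $d=0$. Thus $\beta(a,\mathcal A_s')$ is
the same subspace for all generic $a$. As the generic $a$ span $\mathcal A_s$, this
subspace is $F_s$.
\end{proof}

\section{The vanishing theorem}
We can now prove the effective form of Faltings' criterion on which our results
depend. The bound involves neither the orbifold nor the bundle $W_0$.

\begin{theorem}[Vanishing theorem]\label{th:vanish}
Let $W_0,E$ be non-zero vector bundles over $\X$, with $E$ of rank $n$. Suppose
that
\begin{equation}\label{eq:ss}
\chi(W_0,E)=0,\qquad\chi(W_0,F)\le0\ \mbox{ for all subbundles }F\subset E.
\end{equation}
Then for every integer $m\ge n/2$ there is a deformation $W$ of $W_0\otimes\C^m$
with
\[ \Hom(W,E)=\Ext^1(W,E)=0. \]
\end{theorem}

Here a deformation is a member of a connected family containing
$W_0\otimes\C^m$. Take any $m$-versal family, and use the notation of Section
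\ref{subsec:def}. For $s\in U$ and an ordinary point $p$, define
\[
\begin{split}
I_p(s)&=\on{span}\{\phi_p(w)\,|\ \phi\in H_s,\ w\in W_p\}\subset E_p,\\
I'_p(s)&=\on{span}\{v\circ\psi_p\,|\ \psi\in H'_s,\ v\in W_p^*\}\subset E_p^*.
\end{split}
\]
These subspaces are constant along $\GL(m)$-orbits. Let $\sigma_p,\sigma_p'$ be
their maximal dimensions, which are attained for generic $s$. By
\eqref{eq:petri}, $I_p'(s)$ annihilates $I_p(s)$, and so
\begin{equation}\label{eq:sum}
\sigma_p+\sigma_p'\le n.
\end{equation}
Finally, let
\[ R_p(s)=\{u\in\Hom(W_s,E(p))\,|\ \res_pu\mbox{ takes values in }I_p(s)\}. \]

\begin{proposition}\label{prop:key}
Let $p\ne q$ be ordinary points, and suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\sigma_p<m$ and $\sigma_q<m$;
\item[(b)] $n=2m$ and $\sigma_p=\sigma_p'=\sigma_q=m$.
\end{enumerate}
Then, for generic $s\in U$, the map
$\res_p\colon R_p(s)\to\Hom(W_p,I_p(s))$ is surjective, and
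\begin{equation}\label{eq:key}
u_q(W_q)\subset I_q(s)\qquad\mbox{ for all }u\in R_p(s).
\end{equation}
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:span} to the evaluation maps $\H\otimes\W_p\to E_p$ and
$\H\otimes\W_q\to E_q$, with $\mathcal A=\H$. For generic $s$ we obtain an element
$\phi\in H_s$ with
\[ \on{im}\phi_p=I_p(s),\qquad\on{im}\phi_q=I_q(s),\qquad\rk\phi_q=\sigma_q. \]
Every element of $\Hom(W_p,I_p(s))$ then has the form $\phi_p\circ Y$, so it is a
residue by Lemma \ref{lem:deform}. This proves surjectivity. For \eqref{eq:key} we
treat the two cases separately.

\smallskip
(a) The kernel of $\res_p$ is $H_s$. Hence every $u\in R_p(s)$ is the sum of some
$\dot\phi$ as in Lemma \ref{lem:deform} and an element of $H_s$. The rank of
$\phi_q$ is maximal, so that
\[ u_q(\ker\phi_q)\subset I_q(s). \]
Let $c\in E_q^*$ annihilate $I_q(s)$. The covectors $c\circ u_q\in W_q^*$, for
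$u\in R_p(s)$, all vanish on $\ker\phi_q$. They therefore span a space of
dimension at most $\sigma_q<m$.

Over a dense invariant open subset of $U$, the spaces $R_p(s)$ form an equivariant
vector bundle $\mathcal R_p$, and $s\mapsto I_q(s)$ is an invariant map into an
affine chart of a Grassmannian. Pulling back a frame from this chart, we obtain
invariant maps $s\mapsto c_j(s)\in E_q^*$ whose values form a basis of the
annihilator of $I_q(s)$. Each of them defines an equivariant bundle map
\[ \mathcal R_p\to\W_q^*,\qquad u\mapsto c_j(s)\circ u_q. \]
Over a smaller invariant open subset, the image is an equivariant vector bundle
of weight $\pm1$. We have just seen that its rank is less than $m$. By Lemma
\ref{lem:weight} it is zero, which proves \eqref{eq:key}.

\smallskip
(b) For generic $s$, the space $I_p(s)$ is the annihilator of $I'_p(s)$, by a count
of dimensions. Apply Lemma \ref{lem:span} twice more, with $\mathcal A=\W_q$ and
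with $\mathcal A=\W_p^*$. For generic $s$, and for generic $w\in W_q$ and
$v\in W_p^*$, we obtain
\begin{equation}\label{eq:vw}
\{\phi_q(w)\,|\ \phi\in H_s\}=I_q(s),\qquad
\{v\circ\psi_p\,|\ \psi\in H_s'\}=I_p'(s).
\end{equation}
Let $W^-\subset W$ be the subsheaf of sections whose value at $p$ is annihilated
by $v$. Then $\Hom(W^-,E)$ consists of those $u\in\Hom(W,E(p))$ whose residue has
the form $x\otimes v$ with $x\in E_p$. By \eqref{eq:residue} and \eqref{eq:vw}, such
an $x$ is annihilated by $I_p'(s)$, so it lies in $I_p(s)$. Therefore
\begin{equation}\label{eq:upper}
\dim\Hom(W^-,E)\le\nu+m.
\end{equation}

An ordinary point $q'$ and a line in $W^-_{q'}$ determine a bundle $W'\supset W^-$,
with quotient of length one supported at $q'$. The space $\Hom(W',E)$ consists of
those $u\in\Hom(W^-,E)$ that vanish on this line. The bundles $W'$ form a family
over an irreducible base, and $W$ is a member (for $q'=p$). By Definition
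\ref{def:versal}(iii), the generic member is isomorphic to some $W_{s'}$ with
$s'\in U$. By semicontinuity, all members satisfy $\dim\Hom(W',E)\ge\nu$.

Take $q'=q$ and the line spanned by $w$. Together with \eqref{eq:upper}, we see
that the image of the map
\[ \Hom(W^-,E)\to E_q,\qquad u\mapsto u_q(w) \]
has dimension at most $m$. By \eqref{eq:vw} it contains $I_q(s)$, of dimension $m$.
Hence it equals $I_q(s)$. Since $w$ was generic, \eqref{eq:key} holds for all
$u\in\Hom(W^-,E)$. Finally, by the surjectivity of $\res_p$, the spaces
$\Hom(W^-,E)$ for generic $v$ span $R_p(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:vanish}]
By Lemma \ref{lem:versal} there is an $m$-versal family whose members satisfy
\eqref{eq:ss}, in place of $W_0$. We will show that $\nu=0$ for any such family.
This suffices, since $\chi(W_s,E)=0$.

By \eqref{eq:sum}, and since $n\le2m$, every ordinary point $p$ satisfies one of
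the conditions
\[ \sigma_p<m,\qquad\sigma'_p<m,\qquad\sigma_p=\sigma_p'=m=n/2. \]
One of the three holds on a countably infinite set $Z$ of ordinary points.
Replacing $\W$ by $\W^*$ and $E$ by $E^*\otimes\omega$ interchanges $H_s$ with
$H_s'$, and $\sigma_p$ with $\sigma'_p$. It preserves $\nu$ and $U$. It also
preserves \eqref{eq:ss}, because the subbundles of $E^*\otimes\omega$ are the
bundles $(E/F)^*\otimes\omega$, and
\[ \chi(W^*,(E/F)^*\otimes\omega)=-\chi(W,E/F)=\chi(W,F). \]
We may hence assume that the first or the third condition holds on $Z$. Then
Proposition \ref{prop:key} applies to every pair of distinct points of $Z$. A
countable intersection of dense open subsets of a complex variety is non-empty.
We may therefore fix $s\in U$ for which its conclusions hold for all these pairs.

Let $W=W_s$, and let $I\subset E$ be the smallest subbundle containing the images
of all $\phi\in H_s$. Thus $\dim\Hom(W,I)=\nu$. After removing finitely many points
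from $Z$, we have $I_p=I_p(s)$ for all $p\in Z$.

Let $p\in Z$ and $u\in R_p(s)$. By \eqref{eq:key}, the induced map
$W\to(E/I)(p)$ vanishes at infinitely many points, so it is zero. That is,
$u\in\Hom(W,I(p))$. It follows that
\[ \res_p\colon\Hom(W,I(p))\to\Hom(W_p,I_p) \]
is surjective. By \eqref{eq:residue}, applied to $I$, every
$\psi\in\Hom(I,W\otimes\omega)$ vanishes at $p$. As this holds for all $p\in Z$, we
get $\psi=0$. By Serre duality $\Ext^1(W,I)=0$, and consequently
\[ \nu=\chi(W,I)\le0.\qedhere \]
\end{proof}

\begin{remark}
The bound is attained for $n=4$: by Raynaud's examples \cite{Ray}, the conclusion
may fail for $m=1$.
\end{remark}

\section{Base point freeness}
We return to the moduli space $M$, at an admissible level $k$. Fix a non-trivial
irreducible representation $V$ of $G$, of dimension $n$, and one of its weights
$\mu_0$. Put
\[ N=\ell k,\qquad c_i=-\mu_0\cdot\xi_i,\qquad c=c_1+\cdots+c_r, \]
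and let $\X$ be the orbifold with cone points of order $N$. For a weight $\mu$ of
$V$, let
\[ a_i(\mu)=N(\mu\cdot\xi_i+c_i)=\ell\,(\mu-\mu_0)\cdot\lambda_i. \]
By \eqref{eq:ell} and \eqref{eq:adm}, the numbers $a_i(\mu)$ and $Nc$ are integers.

\subsection{The associated orbifold bundle}
Given $P\in\B$, choose a trivialization near $x_i$ in which the reduction is the
standard one. A weight basis of $V$ then gives a local frame $\{v_\mu\}$ of $V_P$.
Let $E(P)\to\X$ be the bundle that agrees with $V_P$ away from the cone points,
and that has the frame
\begin{equation}\label{eq:frame}
f_\mu=\zeta^{-a_i(\mu)}v_\mu
\end{equation}
in the chart at $\x_i$. Two trivializations differ by an element of the Iwahori
group $\{g(z)\,|\ g(0)\in B\}$. Such an element is a product of a map into $T_\C$,
maps into the positive root subgroups, and maps into the negative root subgroups
that are trivial at $z=0$. Each factor preserves the lattice spanned by the
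$f_\mu$, because $0\le\alpha\cdot\xi_i\le1$ for all positive roots. Hence $E(P)$ is
well-defined, also in families. By \eqref{eq:dynkin} it has degree $nc$.

\begin{lemma}\label{lem:flat}
If $P$ is flat, then $\deg F\le c\,\rk F$ for all subbundles $F\subset E(P)$.
\end{lemma}
\begin{proof}
Write $E=E(P)$, and use the trivialization from Section \ref{subsec:base}. Then
$v_\mu=z^{\mu\cdot\xi_i}e_\mu$, where $\{e_\mu\}$ is a flat unitary frame, and so
$f_\mu=z^{-c_i}e_\mu$. The scalar factor cancels in $\End(E)$. Hence the flat
unitary structure of $\End(E)$ extends over the cone points. By the Chern-Weil
formula, every subbundle of $\End(E)$ has degree $\le 0$. Apply this to
$E^*\otimes F$, which has degree $n(\deg F-c\,\rk F)$.
\end{proof}

Let $\x=\x_1+\cdots+\x_r$, and for a line bundle $J\to X$ put
\[ W_0=\pi^*J\oplus\O(\x)\oplus\cdots\oplus\O((N-1)\x). \]
At each cone point, the isotropy group acts on $W_0$ by its regular
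representation. For integers $a$ one has
\begin{equation}\label{eq:hermite}
\sum_{j=0}^{N-1}\Big\lfloor\frac{a-j}{N}\Big\rfloor=a-N+1.
\end{equation}
If $F\to\X$ is a line bundle, Riemann-Roch on $X$ therefore gives
\[ \chi(W_0,F)=N\deg F+N(1-h)-r(N-1)-\deg J. \]
Since $Nc$ is an integer, we can choose $J$ so that the right hand side is
$N(\deg F-c)$. By additivity,
\begin{equation}\label{eq:euler}
\chi(W_0,F)=N(\deg F-c\,\rk F)
\end{equation}
for all vector bundles $F$.

\subsection{Determinant line bundles}
For a vector bundle $W\to\X$, let $\D_W\to\B$ be the line bundle with fibers
\[ \det\Ext^1(W,E(P))\otimes\det\Hom(W,E(P))^{-1}. \]
If $\chi(W,E(P))=0$, it has a canonical section $\theta_W$, given locally by the
determinant of the differential in a two-term complex computing these groups.
This section is non-zero exactly where both groups vanish.

\begin{proposition}\label{prop:det}
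If $W$ is a deformation of $W_0\otimes\C^m$, then
$\D_W\cong L(k,\lambda)^{m\ell d_V}$.
\end{proposition}
\begin{proof}
The line bundle $\D_W$ is multiplicative for exact sequences in $W$. Consider
first a line bundle $W'=\pi^*J'(\sum_ij_i\x_i)$ as in \eqref{eq:line}. Then
$\Ext^\bullet(W',E(P))$ is the cohomology of $E'\otimes J'^{-1}$ over $X$. Here $E'$
agrees with $V_P$ away from the $x_i$, and near $x_i$ it has the frame
\[ z^{b_i(\mu)}v_\mu,\qquad b_i(\mu)=-\Big\lfloor\frac{a_i(\mu)-j_i}{N}\Big\rfloor. \]
Passing from a bundle to a subsheaf of finite colength multiplies the line
$\det H^1\otimes(\det H^0)^{-1}$ by the determinant of the quotient. Since
$\det V_P$ is trivial, it follows that the twist by $J'^{-1}$ has no effect on the
isomorphism class of $\D_{W'}$.

Now compare $E'$ and $V_P$ with their common subsheaf $V_P(-b\sum_i x_i)$, for
large $b$. The quotients at $x_i$ are associated to representations of the Iwahori
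group. Their determinants are given by characters of this group, and these factor
through $T_\C$. Reading off the weights, we obtain
\[ \D_{W'}\cong L^{d_V}\otimes\bigotimes_{i=1}^r
L_i\Big(\sum_\mu b_i(\mu)\,\mu\Big). \]

The bundle $W$ is an iterated extension of $mN$ such line bundles. Isotropy
representations do not change under deformation. Hence, for each $i$, every value
$j_i=0,\ldots,N-1$ occurs $m$ times. The total exponent of $L$ is
$mNd_V=m\ell d_Vk$. By \eqref{eq:hermite} and \eqref{eq:dynkin}, the total weight at
$x_i$ is
\[ m\sum_\mu\big(N-1-a_i(\mu)\big)\mu=-mN\sum_\mu(\mu\cdot\xi_i)\,\mu
=-m\ell d_V\lambda_i.\qedhere \]
\end{proof}

\begin{theorem}[Base point freeness]\label{th:main}
Let $V$ be a non-trivial irreducible representation of $G$, and let
\[ \kappa=m\,\ell\,d_V\qquad\mbox{ for an integer }m\ge\tfrac12\dim V. \]
Then $L(\kappa k,\kappa\lambda)$ has no base points, for any pointed Riemann
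surface $(X,x_1,\ldots,x_r)$ and any level $k$ weights
$\lambda_1,\ldots,\lambda_r$ whose sum lies in the root lattice. In particular, for
$G=\SU(n)$ one may take for $\kappa$ any integer $\ge n/2$.
\end{theorem}
\begin{proof}
Let $P\in\B$ be flat. By Lemma \ref{lem:flat} and Equation \eqref{eq:euler}, the
bundles $W_0$ and $E(P)$ satisfy \eqref{eq:ss}. Theorem \ref{th:vanish} gives a
deformation $W$ of $W_0\otimes\C^m$ with $\theta_W(P)\ne0$. By Proposition
\ref{prop:det}, $\theta_W$ is a section of $L(\kappa k,\kappa\lambda)$. For the
defining representation of $\SU(n)$ we have $\ell=d_V=1$.
\end{proof}

\section{Examples}
We conclude with the case of closed surfaces, an application to Verlinde numbers,
and the construction of base points in high rank.

\subsection{Closed surfaces}
Let $h\ge2$ and $r=0$. Denote by $\mathcal U(n,d)$ the moduli space of semistable
bundles of rank $n$ and degree $d$, and by $\mathcal{SU}(n,d)$ its subspace of
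bundles with a fixed determinant. A bundle $F$ of slope $h-1-d/n$ defines a line
bundle $\Theta_F$ over $\mathcal U(n,d)$, with a section vanishing exactly where
$H^0(E\otimes F)\neq0$. By Dr\'ezet-Narasimhan \cite{DN}, $\Theta_F$ depends only on
the rank and the determinant of $F$. If $\rk F=mn/\gcd(n,d)$, it restricts to the
$m$-th power of the ample generator $L$ of $\on{Pic}\mathcal{SU}(n,d)$.

\begin{corollary}\label{cor:popa}
\begin{enumerate}
\item[(a)] The line bundle $L^m\to\mathcal{SU}(n,d)$ has no base points for
$m\ge n/2$.
\item[(b)] If $J$ is a line bundle of degree $h-1$, then
$\Theta_J^m\to\mathcal U(n,0)$ has no base points for $m\ge2\lceil n/2\rceil$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Let $W_0$ have rank $n/\gcd(n,d)$ and slope $d/n+1-h$. For $E$ of rank $n$ and
degree $d$, Condition \eqref{eq:ss} says that $E$ is semistable. Apply Theorem
\ref{th:vanish} with $\X=X$, and take $F=W^*$.

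(b) Let $E\in\mathcal U(n,0)$, and write $m=m_1+m_2$ with $m_j\ge n/2$. As in (a),
there are bundles $F_j$ of rank $m_j$ and slope $h-1$ with
$H^0(E\otimes F_j)=0$. This property survives a generic twist by a line bundle of
degree $0$. Hence $\det F_j$ may be chosen freely in a dense open subset of the
relevant component of $\on{Pic}X$. The sum of two dense open subsets of an abelian
variety is the whole variety. We can therefore arrange that $F=F_1\oplus F_2$ has
determinant $J^m$, and then $\Theta_F\cong\Theta_J^m$.
\end{proof}

For $d=0$ and $n\ge2$, part (a) contains the bound $m\ge n-1$ conjectured in
\cite{Po}. Part (b) shows that $m\ge n+1$ always suffices for $\mathcal U(n,0)$.

\subsection{Saturation of Verlinde numbers}
Using the smallest representation of each group, Theorem \ref{th:main} applies
with the following values of $\kappa$:
\[
\begin{array}{c|ccccccccc}
G&\SU(n)&\on{Sp}(n)&\on{Spin}(2n)&\on{Spin}(2n+1)&G_2&F_4&E_6&E_7&E_8\\ \hline
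\kappa&\lceil n/2\rceil&2n&2n&4n+4&24&156&84&336&7440
\end{array}
\]

\begin{corollary}\label{cor:sat}
Let $\kappa$ be as in Theorem \ref{th:main}. For all $h,r\ge 0$, and all level $k$
weights $\lambda_1,\ldots,\lambda_r$ satisfying \eqref{eq:adm}, the following are
equivalent:
\begin{enumerate}
\item[(i)] The equation $\prod_{j=1}^h[a_j,b_j]\,g_1\cdots g_r=e$ has a solution
with $a_j,b_j\in G$ and $g_i\in\Co_i$.
\item[(ii)] $\Q_{jk}(j\lambda)\neq0$ for some integer $j\ge1$.
\item[(iii)] $\Q_{\kappa k}(\kappa\lambda)>0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Condition (i) says that $M$ is non-empty. It implies (iii), by Theorem
\ref{th:main} and \eqref{eq:verlinde}. Clearly (iii) implies (ii), and (ii) implies
(i) because the quantization of an empty quotient is zero.
\end{proof}

For $G=\SU(2)$ we may take $\kappa=1$. For $h=0$ and $r=3$, this recovers the
relation between non-zero fusion coefficients and the Jeffrey-Weitsman polytope
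\cite{JW} recalled in \cite[Section 2.3]{M1}. For $\SU(n)$ in genus $0$, Belkale
\cite{B1} has proved the sharper statement that Corollary \ref{cor:sat} holds with
$\kappa=1$. His theorem gives a non-zero section, but does not exclude base
points. For tensor product multiplicities, the saturation theorem for general $G$
is due to Kapovich-Millson \cite{KM}.

\subsection{Existence of base points}
Our last result shows that the bound in Corollary \ref{cor:popa} has to grow at
least like $\sqrt n$, on every curve of genus $\ge2$. We begin with a lemma from
linear algebra.

\begin{lemma}\label{lem:pencil}
Let $k\ge1$ and $t=2(k+1)^2$. There are $t\times t$ matrices $A_0,A_1,A_2$ such that
\[ A(x,y)=A_0\otimes1+A_1\otimes x+A_2\otimes y \]
is singular for all $k\times k$ matrices $x,y$, but is invertible for some
$(k+1)\times(k+1)$ matrices $x,y$.
\end{lemma}
\begin{proof}
Let $A(x,y)$ be the coefficient matrix of the following $t$ equations, in $t$
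unknown vectors $u_{ij},w_{ij}$ with $0\le i,j\le k$:
\[
u_{i,j+1}=yu_{ij}\ \ (j<k),\qquad w_{kj}=u_{kj},\qquad
w_{ij}=xw_{i+1,j}+u_{ij}\ \ (i<k),\qquad w_{0j}=0.
\]
A solution is determined by the vectors $u_i=u_{i0}$, which are subject to
\begin{equation}\label{eq:ch}
\sum_{i=0}^kx^iy^ju_i=0,\qquad j=0,\ldots,k.
\end{equation}
For matrices of size $k$, let $\sum_i\gamma_iT^i$ be the characteristic polynomial
of $x$. Then $u_i=\gamma_iu$ is a solution for every vector $u$. For size $k+1$, let
$x$ be diagonal with distinct entries $t_0,\ldots,t_k$, and let $y$ be a cyclic
permutation matrix of order $k+1$. Then \eqref{eq:ch} says that each component of
the polynomial $\sum_iu_iT^i$ vanishes at all of $t_0,\ldots,t_k$. Hence all $u_i$
are zero.
\end{proof}

\begin{theorem}\label{th:lower}
Suppose $h\ge2$, $k\ge 1$ and $n\ge6(k+1)^2$. Then $L^k\to\mathcal{SU}(n,0)$ has a
base point.
\end{theorem}
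\begin{proof}
Fix points $p\ne q$ of $X$, and line bundles $J_0,J_1,J_2$ of degree $0$ with
trivializations of their fibers at $p$ and $q$. Call a bundle $F$ of slope $h-1$
\emph{regular} if
\[ H^0(F\otimes J_a)=0\ \ (a=0,1,2),\qquad H^0(F\otimes J_0(p-q))=0. \]
For regular $F$, the residue is an isomorphism $H^0(F\otimes J_a(p))\to F_p$. Its
inverse, followed by evaluation at $q$, is a map $g_a\colon F_p\to F_q$ with kernel
$H^0(F\otimes J_a(p-q))$. In particular $g_0$ is invertible, and we put
\[ x(F)=g_0^{-1}g_1,\qquad y(F)=g_0^{-1}g_2. \]

We first choose the $J_a$. The theta divisor in $\on{Pic}^{h-1}X$ is irreducible of
positive dimension, and it is not invariant under any non-zero translation. Given
a line bundle $F_*$ of degree $h-1$, we may therefore choose $J_0$ and
$J_1\not\cong J_2$ in such a way that $F_*$ is regular and
$H^0(F_*\otimes J_a(p-q))\ne0$ for $a=1,2$. On the open set of regular line bundles,
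$x$ and $y$ are functions. Their zero sets are two distinct translates of the
theta divisor, both passing through $F_*$. The fiber of $(x,y)$ through $F_*$ thus
has codimension $2$, so this map to $\C^2$ is dominant. Let $F_0$ be a regular line
bundle at which $dx,dy$ are independent.

Next, let $\eta_1,\ldots,\eta_h$ be a basis of antiholomorphic $1$-forms. For
$Y\in\mathfrak{gl}(k+1)^h$, let $F_Y$ be the bundle $F_0\otimes\C^{k+1}$ with the
holomorphic structure $\bar\partial+\sum_j\eta_j\otimes Y_j$. It is regular for small
$Y$, and
\[ Y\mapsto(x(F_Y),y(F_Y))\in\mathfrak{gl}(k+1)^2 \]
is a holomorphic map, equivariant for conjugation. For diagonal $Y_j$, the bundle
$F_Y$ is a sum of line bundles. Hence the differential at $0$ agrees with
$(dx,dy)\otimes\on{id}$ on diagonal matrices. By equivariance and linearity it does
so everywhere, and so it is surjective. The image of our map therefore contains an
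open set. By Lemma \ref{lem:pencil}, there is a regular bundle $F'$ of rank $k+1$
for which $A(x(F'),y(F'))$ is invertible.

Let $E$ be the sheaf of sections $(u_0,u_1,u_2)$ of $\bigoplus_aJ_a(p)\otimes\C^t$
satisfying
\[ \res_pu_0=\res_pu_1=\res_pu_2,\qquad\sum_{a=0}^2A_au_a(q)=0. \]
The last condition consists of $t$ independent equations, since some $A(x,y)$ is
invertible. Hence $E$ is a vector bundle of rank $3t=6(k+1)^2$ and degree
$3t-2t-t=0$. For regular $F$, a section of $E\otimes F$ is determined by its common
residue in $\C^t\otimes F_p$, and we find
\[ H^0(E\otimes F)\cong\ker A(x(F),y(F)). \]
In particular $H^0(E\otimes F')=0$. This implies that $E$ is semistable: for a
subbundle $E'$ of positive degree, $E'\otimes F'$ would have a section by
Riemann-Roch. On the other hand, $H^0(E\otimes F)\ne0$ for all regular $F$ of rank
$k$. These form a non-empty open subset of the irreducible variety
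$\mathcal U(k,k(h-1))$. By semicontinuity, $H^0(E\otimes F)\ne0$ for all $F$ in this
variety.

The same property holds for $E\oplus\O^{n-3t}$, and for its twist by any line bundle
of degree $0$. Choose the twist so that the determinant is trivial. By the strange
duality theorem \cite{B2,MO}, the sections defined by the bundles
$F\in\mathcal U(k,k(h-1))$ span $H^0(\mathcal{SU}(n,0),L^k)$. They all vanish at the
point just constructed.
\end{proof}

\end{document}
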